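\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\ta}{\mathtt a}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lo}{^{\mathrm{lo}}}
\newcommand{\hi}{^{\mathrm{hi}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{\textbf{Quasi-periodic solutions of completely resonant wave equations on an interval and on $\Sp$}}
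\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct small amplitude quasi-periodic solutions, with any prescribed number of frequencies, of the massless string equation $u_{tt}-u_{xx}\pm u^3+O(u^4)=0$ with Dirichlet boundary conditions, and of the conformal cubic Klein-Gordon equation on $\Sp$. No external parameter is used, and the frequency vectors fill a set of positive measure. The invariant tori branch off a mountain pass critical point of the resonant system. For the string, a bound on the critical level controls the linearized spectrum and the twist, which allows us to apply KAM theory although the Birkhoff normal form at the origin is resonant.
\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this paper is to extend KAM theory to the two completely resonant equations
\begin{gather}
\partial_{tt}u-\partial_{xx}u+f(x,u)=0,\qquad u(t,0)=u(t,\pi)=0,\label{string}\\
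\partial_{tt}\phi-\Delta_{\Sp}\phi+\phi+f(\phi)=0,\qquad \phi:\R\times\Sp\to\R,\label{sphere}
\end{gather}
which we call the \emph{string} and the \emph{sphere}. The nonlinearity is real analytic near $[0,\pi]\times\{0\}$, does not depend on $x$ in \eqref{sphere}, and satisfies
\begin{equation}\label{f}
f=\varsigma u^3+O(u^4),\qquad \varsigma=\pm1 .
\end{equation}

If a mass term $mu$, $m>0$, is added to the cubic string, invariant tori of every finite dimension exist by the theorems of Bobenko-Kuksin \cite{BK} and P\"oschel \cite{P2}. The mass makes the linear frequencies $\sqrt{j^2+m}$ nonresonant at order four. For $m=0$ all of them are integers, and the quartic normal form is no longer a function of the actions. Periodic solutions of \eqref{string} have been studied extensively, but to our knowledge the existence of KAM tori has remained open, even for $f=u^3$.

Equation \eqref{sphere} has the same linear frequencies. It is a model for the dynamics near anti-de Sitter space \cite{Biz}, where solutions with many frequencies have been proposed on numerical grounds \cite{CSW}. Whether \eqref{sphere}, with $f=\phi^3$, has quasi-periodic solutions is posed as an open question by Silimbani \cite[Section 1.1]{Sil}.

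We answer both questions. Our starting point is the idea used for periodic solutions by Berti, Langella and Silimbani \cite{BLS}, following Berti and Bolle \cite{BB1}: rather than solving the resonant system explicitly, one uses the compactness of its nonlinear term to find a mountain pass critical point. We show that this characterization also yields the quantitative information needed in KAM theory.

\subsection{Main results}

\begin{definition}[Elliptic tori]
An \emph{elliptic torus} with frequency $\omega\in\R^{n+1}$ is a real analytic embedding $\varphi\mapsto(U,\omega\cdot\partial_\varphi U)(\varphi,\cdot)$ of $\T^{n+1}$ into $H^2\times H^1$ such that $\omega$ is rationally independent, $U(\omega t,x)$ solves the equation, and the torus is linearly stable. The last condition means that, in suitable symplectic coordinates near the torus, the Hamiltonian is, up to a constant,
\[
\omega\cdot y+\sum\nolimits_j\Omega_j|\zeta_j|^2+O(|y|^2+|y|\|\zeta\|+\|\zeta\|^3),\qquad\Omega_j\in\R .
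\]
\end{definition}

\begin{theorem}[String]\label{thm1}
Assume \eqref{f}, let $n\ge1$ and put $\delta:=1/(12n+18)$. There are infinitely many vectors $J=(J_1,\dots,J_n)$ of distinct odd integers larger than $1$ with the following property. For every small $\ep>0$ there is a set $\mathcal O_\ep\subset\R^{n+1}$ of positive Lebesgue measure, within distance $O(\ep)$ of $(1,J)$, such that:
\begin{enumerate}
\item[(i)] for each $\omega\in\mathcal O_\ep$, equation \eqref{string} has an elliptic torus $U$ with frequency $\omega$;
\item[(ii)] for some $\lambda\in[1,2]$ and all $\varphi=(\varphi_0,\dots,\varphi_n)$,
\begin{equation}\label{shape}
\|U(\varphi,\cdot)-\sqrt{\lambda\ep}\,v_*(\varphi_0,\cdot)\|_{H^2}\le C\ep^{(1+\delta)/2},
\end{equation}
where $v_*$ is a fixed nonzero solution of the linear equation and $C=C(f,J)$.
\end{enumerate}
\end{theorem}

Here $v_*(t,x)=\sqrt2(\eta_*(t+x)-\eta_*(t-x))$, with $\eta_*$ the critical point of Lemma \ref{mp}.

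\begin{theorem}[Sphere]\label{thm2}
The conclusions of Theorem \ref{thm1} hold for equation \eqref{sphere}, with $v_*=\sqrt{8/3}\cos t$, in the phase space of spherically symmetric functions which are even under reflection across the equator.
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item (Regularity) The solutions are analytic in time with values in $H^2$. By the equation they are smooth in $(t,x)$.
\item (Measure) The tori are labelled by all points of a box of actions, except for a subset of relative measure $O(\ep^\delta)$, see Lemma \ref{measure}.
\item (Symmetry) For the string we impose no symmetry on $f$, and linear stability holds in the whole phase space. For the sphere it holds within the symmetry class.
\item (Large solutions) If $f=\pm u^3$, the scaling $u\mapsto mu(mt,mx)$, with $m$ an integer and $u$ extended to an odd $2\pi$-periodic function, gives quasi-periodic solutions of \eqref{string} of arbitrarily large amplitude.
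\end{enumerate}

\noindent\textbf{Related literature.}
KAM theory for wave equations began with Kuksin \cite{Ku} and Wayne \cite{Wa}, who used a potential as a parameter. Small periodic solutions of \eqref{string} were found for frequency sets of measure zero in \cite{BP,BB1}, and of positive measure in \cite{GMP,BB2}. For \eqref{sphere} the corresponding results are \cite{CS,BLS} and \cite{Sil}. Ficek and Maliborski \cite{FM} recently gave a computer assisted construction of large periodic solutions.

The results on quasi-periodic solutions of completely resonant wave equations closest to ours concern periodic boundary conditions. Procesi \cite{Pr} superposed two travelling waves and obtained two frequencies in a set of measure zero; see also \cite{Ba,BPr}. Yuan \cite{Yu} obtained elliptic tori of higher dimension near solutions which are constant in space. Dirichlet conditions allow neither constant solutions nor independent travelling waves.

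We borrow several further ideas. The use of an extremum of the averaged Hamiltonian on an energy sphere to obtain stability is due to Bambusi and Nekhoroshev \cite{BN}. The branching of tori from a given elliptic torus, under nonresonance and twist assumptions, was studied by Berti and Biasco \cite{BBi}. The resonant system of \eqref{sphere} was derived in \cite{Biz}, and its ground state was analysed in \cite{BHP}. Apart from standard functional analysis, the only result used without proof is P\"oschel's abstract KAM theorem \cite{P1}, stated as Theorem \ref{KAM}.

\subsection{Ideas of proof}

After one averaging step and a rescaling, the Hamiltonian is $E+\varsigma\ep Z+O(\ep^{3/2})$, where $E$ is the linear energy and the quartic form $Z$ commutes with $E$.

\begin{itemize}
\item[] \textbf{Problem:} KAM theory perturbs a family of elliptic tori. Since $Z$ couples all the modes, no such family is visible in the linear action variables.
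\end{itemize}

A critical point $\eta_*$ of $E-Z$ generates a periodic orbit, and we look for tori near it.
\begin{itemize}
\item In Section \ref{sec.var} we take the mountain pass critical point. For the string, comparison of its level with that of $\cos x$ shows that the normal frequencies are $j+\varsigma\ep\mu_j$ to first order, with $0<\mu_j<1$ and $\mu_j=c/j-d/j^3+O(j^{-4})$, where $c>0$ and $d\ge0$. Thus the orbit acts as a mass on the other modes.
\item In Section \ref{sec.nf} we excite $n$ high modes $J_1,\dots,J_n$, normalize to high order, and compute the twist for large $J$. The same bound on the level shows that the twist is nondegenerate.
\item In Section \ref{sec.sites} we choose $J$. The twist is weak, so it does not control all the divisors of order up to $|J|$. We exclude those of bounded order by an arithmetic argument, and the remaining ones by the signs of $c$ and $d$.
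\item In Section \ref{sec.kam} we apply the KAM theorem. The Diophantine constant must be much smaller than $\ep$, and we prove the measure estimate in this regime.
\end{itemize}
For a cubic term, Sobolev embeddings provide the compactness and smoothing for which the quintic problem in \cite{BLS} needs Strichartz estimates.

\smallskip\noindent\emph{Notation:} $\T:=\R/2\pi\Z$. For a function $g$ on $\T$, $\av g$ is its mean, $\|g\|^2:=\av{|g|^2}$, $\hat g_k$ are its Fourier coefficients, and $\tau_\theta g:=g(\cdot+\theta)$. For vectors, $|k|:=\sum|k_a|$. The relations $\lesssim$, $\asymp$ hold up to positive constants.

\section{Functional setting}

\subsection{Hamiltonian formulation}

For the sphere let $x\in[0,\pi]$ be the polar angle and set $u:=\phi\sin x$. Then $(1-\Delta_{\Sp})\phi=-u_{xx}/\sin x$, and $\phi\mapsto u$ identifies the spherically symmetric functions in $H^s(\Sp)$ with the odd functions in $H^s(\T)$. In both cases we write
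\[
u(x)=\eta(x)-\eta(-x),\qquad \partial_tu(x)=\eta'(x)-\eta'(-x),
\]
with $\eta\in H^2(\T)$ real and of zero mean. For the sphere, the equatorial symmetry means that $\eta$ has only odd harmonics. The positive modes are thus $\{1\}\cup\cJ$, where
\[
\cJ:=\{2,3,4,\dots\}\ \text{(string)},\qquad \cJ:=\{3,5,7,\dots\}\ \text{(sphere)}.
\]
We set $\cJ_\pm:=\cJ\cup(-\cJ)$. Put $z_j:=\sqrt{2|j|}\,\hat\eta_j$, so that $z_{-j}=\bar z_j$, and let $\ell^2_p$ be the space with norm $\|z\|_p^2:=\sum|j|^{2p}|z_j|^2$. The phase space is $\ell^2_{3/2}$, with Liouville form $\av{\eta'd\eta}=\sum_{j>0}\im(\bar z_jdz_j)$. The equations become $\dot z_j=\{z_j,H\}=\ii\partial_{\bar z_j}H$, $j>0$, where
\[
H=E+G,\qquad E:=\av{\eta'^2}=\sum_{j>0}j|z_j|^2 .
\]
With $F$ the primitive of $f$ vanishing at $u=0$, the function $G$ is $\frac1{2\pi}\int_0^\pi F(x,u)dx$ for the string and $\frac1{2\pi}\int_0^\pi F(\phi)\sin^2x\,dx$ for the sphere. The flow of $E$ is $\tau_t$.

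We call a real Hamiltonian $P$ \emph{regular} if $P$ and $\partial_zP$ extend to bounded analytic maps, with values in $\C$ and $\ell^2_{5/2}$, on a complex neighbourhood of the domain in $\ell^2_{3/2}$. The same definition applies when finitely many modes are replaced by action-angle variables. The flow $\Phi$ of a regular Hamiltonian differs from the identity by an analytic map into $\ell^2_{5/2}$. Since $X_{P\circ\Phi}=(d\Phi)^{-1}X_P\circ\Phi$, regularity is preserved, on smaller domains, by composition with such flows and by Poisson brackets.

As $H^2(0,\pi)$ and $H^2(\Sp)$ are algebras and $f$ vanishes at $u=0$, the Hamiltonian $G$ is regular near $0$.

\subsection{The resonant system}

Define
\begin{equation}\label{Z}
Z:=\begin{cases}
\frac12\big(\av{\eta^4}+3\av{\eta^2}^2\big)&\text{(string)},\\[1mm]
\displaystyle\frac12\sum_{\substack{i+j=k+l\\ i,j,k,l>0}}\frac{\min(i,j,k,l)}{\sqrt{ijkl}}\,z_iz_j\bar z_k\bar z_l&\text{(sphere)}.
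\end{cases}
\end{equation}

\begin{lemma}[Averaging]\label{averaging}
Let $\kappa_0:=1/2$ for the string and $\kappa_0:=3$ for the sphere. After a symplectic change of variables $z\mapsto z+O(\|z\|_{3/2}^3)$ and the rescaling $z\mapsto\sqrt{\ep/\kappa_0}\,z$, the Hamiltonian is
\begin{equation}\label{Heps}
H_\ep=E+\varsigma\ep Z+\ep^{3/2}R_\ep .
\end{equation}
On any fixed ball, $Z$ and $R_\ep$ are regular, uniformly for small $\ep$.
\end{lemma}

\begin{proof}
Let $G_4$ be the quartic part of $G$ and $\bar G_4$ the time average of $G_4\circ\tau_t$. For the string, $\bar G_4$ is the mean of $\frac\varsigma8(\eta(x)-\eta(y))^4$ over $\T^2$, which is $\varsigma Z/2$.

For the sphere, $\phi=2\ii\sum_{j>0}(\hat\eta_j-\hat\eta_{-j})e_j$, where $e_j:=\sin jx/\sin x$ are orthonormal for $\frac2\pi\sin^2x\,dx$ and $e_ie_j=e_{|i-j|+1}+e_{|i-j|+3}+\dots+e_{i+j-1}$. Hence the integral of $e_ie_je_ke_l$ is $\min(i,j,k,l)$ if $i+j=k+l$, and $0$ if $l=i+j+k$. This gives $\bar G_4=3\varsigma Z$.

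The polynomial $\chi:=\frac1{2\pi}\int_0^{2\pi}t\,(G_4-\bar G_4)\circ\tau_t\,dt$ is regular, and $\{\chi,E\}=G_4-\bar G_4$. Its time one flow transforms $H$ into $E+\bar G_4$ plus a regular term of order five. Rescaling gives \eqref{Heps}.
\end{proof}

\section{Variational solution of the resonant system}\label{sec.var}

Given a nonzero critical point $\eta_*$ of $E-Z$, we set $E_*:=E(\eta_*)=2Z(\eta_*)$ and
\begin{gather*}
W(h):=\tfrac12d^2Z(\eta_*)[h,\bar h],\qquad Q(h):=\|h'\|^2-W(h),\qquad D(h):=\sum\nolimits_k k|\hat h_k|^2,\\
Y:=\{h:\ \av{\eta_*'h}=\av{\eta_*''h}=0\}.
\end{gather*}
Here $h\in H^1(\T,\C)$ has zero mean, and only odd harmonics in the case of the sphere. We also write $|g|_\sigma:=\sum_me^{\sigma|m|}|\hat g_m|$.

\begin{proposition}[Critical point and its spectrum]\label{spec}
There is a real analytic critical point $\eta_*$ of $E-Z$, with only odd harmonics and nonzero first harmonic, and there are functions $h_j=\bar h_{-j}$ and numbers $\mu_j=-\mu_{-j}$, $\nu_j:=j-\mu_j$, for $j\in\cJ_\pm$, such that:
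\begin{enumerate}
\item[(a)] The $h_j$ span a dense subspace of $Y$, the harmonics of $h_j$ have the parity of $j$, and
\[
Q\Big(\sum w_jh_j\Big)=\frac12\sum|\nu_j||w_j|^2,\qquad D\Big(\sum w_jh_j\Big)=\frac12\sum\sgn(j)|w_j|^2 .
\]
\item[(b)] $0<\mu_j<1$ for all $j\in\cJ$, and for some $c>0$, $d\ge0$,
\begin{equation}\label{mu}
\mu_j=cj^{-1}-dj^{-3}+O(j^{-4}).
\end{equation}
\item[(c)] $h_j=(2|j|)^{-1/2}e^{\ii jx}p_j(x)$, where $|p_j-1|_\sigma\lesssim|j|^{-1}$ and $|\eta_*|_\sigma<\infty$ for some $\sigma>0$.
\end{enumerate}
\end{proposition}

In particular $|\mu_j|\asymp|j|^{-1}$ and $\sup|\mu_j|<1$. We treat the two equations separately.

\subsection{Case of the sphere}

Take $\eta_*=\sqrt2\cos x$, that is $z_1=1$ and $z_j=0$ for $j\in\cJ$. This is the ground state studied in \cite{BHP}. By \eqref{Z} it is a critical point, $E_*=1$, $Y=\{z_{\pm1}=0\}$, and $W=\sum_{j\in\cJ}\frac2j|z_j|^2$ on real elements of $Y$. Proposition \ref{spec} holds with $p_j=1$ and $\mu_j=2/j$.

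\subsection{Case of the string}

We split functions as $h=h\lo+h\hi$, where $h\lo$ contains the harmonics $\pm1$.

\begin{lemma}[Mountain pass critical point]\label{mp}
There is a real analytic critical point $\eta_*\neq0$ of $E-Z$, with only odd harmonics, such that, setting $\psi:=\eta_*\hi$,
\begin{equation}\label{apriori}
\begin{gathered}
\tfrac4{21}\le E_*\le\tfrac29,\qquad \|\eta_*\|_{L^\infty}^2\le\tfrac12,\\
\|\psi''\|^2\le\tfrac{1}{16}E_*,\qquad\|\psi'\|^2\le\tfrac1{144}E_*,\qquad\|\eta_*\lo\|^2\ge\tfrac{143}{144}E_* .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Since $H^1(\T)$ embeds compactly in $L^4$, the quotient $Z/E^2$ attains its maximum among real functions with odd harmonics. Let $\eta_*$ be a maximizer, scaled so that $E=2Z$. This is the mountain pass point of $E-Z$ in that class. With $M_*:=\|\eta_*\|^2\le E_*$, it solves
\begin{equation}\label{ODE}
-\eta_*''=\eta_*^3+3M_*\eta_* ,
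\end{equation}
because the right hand side has only odd harmonics. Hence $\eta_*$ is analytic, and critical in the whole space. Comparison with $\cos x$ gives $1/E_*=\max 2Z/E^2\ge9/2$.

Let $s:=\|\eta_*\|_{L^\infty}$. The sum of $k^{-2}$ over all odd $k\in\Z$ is $\pi^2/4<3$. By Cauchy-Schwarz, $s^2\le\pi^2E_*/4\le\pi^2/18$ and $\|\psi\|_{L^\infty}\le\|\psi'\|$. Projecting \eqref{ODE} we get
\[
-\psi''-\big(3M_*+\tfrac34s^2\big)\psi=\big(\eta_*^3-\tfrac34s^2\eta_*\big)\hi .
\]
Now $3M_*+\frac34s^2\le\frac98$, the harmonics of $\psi$ satisfy $|k|\ge3$, and $|y^3-\frac34s^2y|\le s^3/4$ for $|y|\le s$. Therefore
\[
\tfrac78\|\psi''\|\le\tfrac14s^3\le\tfrac{\pi^3}{144}\sqrt{E_*}.
\]
Since $\pi^3/126<1/4$, this bounds $\|\psi''\|$. The next two bounds follow from $\|\psi'\|\le\|\psi''\|/3$ and $\|\eta_*\lo\|^2=E_*-\|\psi'\|^2$.

Finally $s\le(\sqrt2+\frac1{12})\sqrt{E_*}\le\frac32\sqrt{E_*}$. Thus $s^2\le1/2$, and $E_*=\av{\eta_*^4}+3M_*^2\le\frac{21}4E_*^2$.
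\end{proof}

For this critical point
\begin{equation}\label{W}
W(h)=\av{V|h|^2}+6|\av{\eta_*h}|^2,\qquad V:=3\eta_*^2+3M_*,\qquad 0<V\le\tfrac{13}6 .
\end{equation}
We define $c:=\av V=6M_*$. By \eqref{apriori},
\begin{equation}\label{cbound}
c^2/E_*\ge36\big(\tfrac{143}{144}\big)^2\tfrac4{21}>\tfrac{20}3 .
\end{equation}

\begin{lemma}[Coercivity]\label{coercive}
For $h\in Y$ one has $Q(h)\asymp\|h'\|^2$ and $72|\av{\eta_*h}|^2\le\frac23Q(h)$.
\end{lemma}

\begin{proof}
We may take $h$ real. The conditions defining $Y$ read
\[
\av{(\eta_*\lo)'h\lo}=-\av{\psi'h\hi},\qquad\av{\eta_*\lo h\lo}=\av{\psi''h\hi}.
\]
By \eqref{apriori} they imply $\|h\lo\|^2\le\frac{10}{143}\|h\hi\|^2$ and $\av{\eta_*h}^2=\av{(\psi+\psi'')h\hi}^2\le\frac1{72}\|h\hi\|^2$. Then \eqref{W} gives
\[
Q(h)\ge\big(4-\tfrac{13}6-\tfrac1{12}\big)\|h\hi\|^2-\tfrac76\|h\lo\|^2\ge\tfrac32\|h\hi\|^2\gtrsim\|h\|^2 .
\]
Both claims follow, since $\|h'\|^2=Q(h)+W(h)$.
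\end{proof}

\begin{proof}[Proof of Proposition \ref{spec}]
{\sc Step 1.} \emph{Diagonalization.}
By \eqref{ODE}, $Q(\eta_*',h)=0$ and $Q(\eta_*,h)=2\av{\eta_*''\bar h}$ for all $h$. Moreover $D(\eta_*)=D(\eta_*')=0$ and $|D(\eta_*,\eta_*')|=E_*$. Hence $Y$ is complementary to the plane spanned by $\eta_*,\eta_*'$, and orthogonal to it for both $Q$ and $D$. On this plane $Q-\nu D$ has signature $(1,1)$ for every $\nu>0$.

On $Y$ the form $Q$ is a scalar product, and $D$ is compact and nondegenerate. So $Y$ has a $Q$-orthogonal basis of solutions of $Q(h,\cdot)=\nu D(h,\cdot)$, with $\nu\in\R\setminus\{0\}$. By orthogonality this identity holds on the whole space, that is
\begin{equation}\label{eigen}
-h''+\ii\nu h'=Vh-\av{Vh}+6\av{\eta_*h}\eta_* .
\end{equation}
Conjugation changes the sign of $\nu$. Even and odd harmonics decouple, and we work in each class separately. The number of eigenvalues in $(0,\nu)$ is the Morse index of $Q-\nu D$ in the even class, and this index minus one in the odd class.

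{\sc Step 2.} \emph{Location of the eigenvalues.}
Fix $j\ge2$ and consider the class with the parity of $j$. We have
\[
(Q-\nu D)(h)=\sum\nolimits_k k(k-\nu)|\hat h_k|^2-W(h).
\]
For $\nu=j$ this is negative definite on the span of the harmonics $1\le k\le j$. For $\nu=j-1$ we claim that it is positive definite on functions without the harmonics $1\le k\le j-1$.

If $j\ge3$, then $k(k-j+1)\ge3$ for the remaining $k$. Also $\hat h_1=0$, so that $|\av{\eta_*h}|^2\le(\frac12\|\eta_*\lo\|^2+\|\psi\|^2)\|h\|^2\le\frac19\|h\|^2$. Thus $W(h)\le\frac{17}6\|h\|^2$, and the claim follows.

If $j=2$, write $h=\hat h_2e^{2\ii x}+g$. The sum is at least $2|\hat h_2|^2+6\|g\|^2$. Since $\av{\eta_*h}=0$ and $\|\eta_*h\|^2\le\frac32M_*|\hat h_2|^2+\frac32\|g\|^2$, we have $W(h)\le\frac53|\hat h_2|^2+\frac{31}6\|g\|^2$. The claim follows again.

Let $m$ be the number of integers in $[2,j]$ with the parity of $j$. We have shown that the class has at least $m$ eigenvalues in $(0,j)$, and at most $m-1$ in $(0,j-1]$. So its $m$-th positive eigenvalue, which we call $\nu_j$, lies in $(j-1,j)$. Normalizing the eigenfunction by $D(h_j)=1/2$, we obtain (a) and $0<\mu_j<1$.

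{\sc Step 3.} \emph{Asymptotics.}
By \eqref{eigen}, all the $h_j$ extend to a strip where $\eta_*$ is analytic. So $|p_j|_\sigma<\infty$ for a fixed $\sigma>0$, and it suffices to consider large $j>0$. For $p=p_j$, equation \eqref{eigen} reads
\begin{equation}\label{peq}
-p''-\ii(j+\mu_j)p'+j\mu_jp=Vp+e^{-\ii jx}\big(6\av{\eta_*e^{\ii jx}p}\eta_*-\av{Ve^{\ii jx}p}\big).
\end{equation}
The two averages are $O(e^{-\sigma j}|p|_\sigma)$, so the right hand side has $|\cdot|_\sigma$-norm $O(|p|_\sigma)$. The left hand side multiplies $\hat p_m$ by $(j+m)(m+\mu_j)$. Only even $m\ne-j$ occur, and for $m\neq0$ this factor has modulus at least $j/4$. Thus $|p-\hat p_0|_\sigma\lesssim|p|_\sigma/j$. The normalization $\sum(j+m)|\hat p_m|^2=j$ now gives (c), after multiplying $h_j$ by a phase.

Put $y:=p'/p$. Then $y,y'=O(1/j)$ and $\av y=0$, and \eqref{peq} gives
\[
-y'-y^2-\ii(j+\mu_j)y+j\mu_j=V+O(e^{-\sigma j}).
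\]
Taking the mean, $j\mu_j=c+\av{y^2}+O(e^{-\sigma j})$. Substituting back, $y=\ii(V-c)/j+O(j^{-2})$. This proves \eqref{mu} with $d=\|V-c\|^2$.
\end{proof}

\section{Normal form near the critical point}\label{sec.nf}

\subsection{Symplectic coordinates}

For $\theta\in\T$, $I>0$ and small $\zeta=(\zeta_j)_{j\in\cJ_\pm}\in\ell^2_{3/2}$, with $\zeta_{-j}=\bar\zeta_j$, define
\begin{gather*}
w_j:=e^{-\ii j\theta}\zeta_j,\qquad h:=\sum_{j\in\cJ_\pm}w_jh_j,\qquad\Lambda:=\sum_{j\in\cJ}\mu_j|\zeta_j|^2,\\
\Psi(\theta,I,\zeta):=\tau_\theta(\ta\eta_*+h),\qquad\ta:=\big((I+\Lambda-W(h))/E_*\big)^{1/2}.
\end{gather*}
The phases $e^{-\ii j\theta}$ compensate the loss of derivatives caused by $\tau_\theta$.

\begin{lemma}[Coordinates]\label{coord}
Near $\T\times[E_*/2,3E_*]\times\{0\}$ the map $\Psi$ is an analytic diffeomorphism onto its image. It pulls the Liouville form back to $Id\theta+\sum_{j\in\cJ}\im(\bar\zeta_jd\zeta_j)$, and regular Hamiltonians back to regular ones. Moreover
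\begin{align}
E\circ\Psi&=I+\sum\nolimits_{j\in\cJ}j|\zeta_j|^2,\label{EPsi}\\
Z\circ\Psi&=\frac{(I+\Lambda)^2}{2E_*}+\frac\ta6\,d^3Z(\eta_*)[h,h,h]+Z(h)-\frac{W(h)^2}{2E_*}.\label{ZPsi}
\end{align}
\end{lemma}

\begin{proof}
We have $\tau_\theta h=L_\theta\zeta:=\sum\zeta_j(2|j|)^{-1/2}e^{\ii jx}p_j(x+\theta)$. By Proposition \ref{spec}(c), for $|\im\theta|\le\sigma/4$ the matrix of $L_\theta$ in the coordinates $z$ is $\delta_{kj}+O(|j|^{-1}e^{-\sigma|k-j|/2})$. So $L_\theta$ and its transpose are bounded on every $\ell^2_p$ and analytic in $\theta$, and $L_\theta$ differs from the inclusion by a compact operator. The functions $\Lambda$ and $W(h)=\frac12d^2Z(\tau_\theta\eta_*)[L_\theta\zeta,L_\theta\zeta]$ are regular, hence so is $\ta$. It follows that $\Psi$ is analytic and, by the chain rule, preserves regularity.

Since $h\in Y$, we have $E\circ\Psi=\ta^2E_*+Q(h)+W(h)$, which is \eqref{EPsi}. Also $dZ(\eta_*)h=dE(\eta_*)h=0$, so
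\[
Z\circ\Psi=\tfrac12\ta^4E_*+\ta^2W(h)+\tfrac\ta6d^3Z(\eta_*)[h,h,h]+Z(h),
\]
which is \eqref{ZPsi}. By $\av{\eta_*'h}=0$ and Proposition \ref{spec}(a), the pullback of $\av{\eta'd\eta}$ is
\[
(E\circ\Psi)\,d\theta+\sum\nolimits_{j\in\cJ}\im(\bar w_jdw_j)=Id\theta+\sum\nolimits_{j\in\cJ}\im(\bar\zeta_jd\zeta_j).
\]
Thus $d\Psi$ is symplectic, hence injective. It is Fredholm of index zero, hence invertible. Finally $\Psi$ is injective on the compact set $\T\times[E_*/2,3E_*]\times\{0\}$, because the first harmonic of $\eta_*$ is nonzero, and therefore on a neighbourhood of it.
\end{proof}

\subsection{Birkhoff normal form}

Choose \emph{tangential sites} $S=\{J_1,\dots,J_n\}\subset\cJ$. Set $\cN:=\cJ\setminus S$ and $\cN_0:=\cN\cup(-\cN)\cup\{0\}$. We write $\nu_S:=(\nu_{J_a})_a$, $\mu_S:=(\mu_{J_a})_a$, $\mathbf I:=(|\zeta_{J_a}|^2)_a$ and $\zeta_\perp:=(\zeta_j)_{j\in\pm\cN}$. The sequences $\mu_j,\nu_j$, and the sequences $B_j,\beta_j,\mathsf g_j,\Omega_j$ defined below, are extended as odd functions of $j$ vanishing at $j=0$.

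\begin{definition}
The sites are \emph{$K$-nonresonant} if
\[
\inf\big\{|k\cdot\nu_S+\nu_i+\nu_j|:\ k\in\Z^n,\ 0<|k|\le K,\ i,j\in\cN_0\big\}>0 .
\]
\end{definition}

\begin{lemma}[Normal form]\label{BNF}
Let the sites be $K$-nonresonant, $K\ge4$. There is a composition $\Gamma$ of flows of regular Hamiltonians of order at least three in $\zeta$, which preserves $E\circ\Psi$, such that
\[
Z\circ\Psi\circ\Gamma=\mathsf h(I,\mathbf I)+\sum_{j\in\cN}\mathsf g_j(I,\mathbf I)|\zeta_j|^2+R_1+R_2 .
\]
Here $R_1=O(\|\zeta_\perp\|_{3/2}^3)$ and $R_2=O(\|\zeta\|_{3/2}^{K+1})$ are regular. The functions $\mathsf h$ and $j\mathsf g_j$ are analytic and uniformly bounded, and
\begin{equation}\label{hg}
\begin{aligned}
\mathsf h&=\frac{(I+\mu_S\cdot\mathbf I)^2}{2E_*}+\frac12A\mathbf I\cdot\mathbf I+O(|\mathbf I|^3),\\
\mathsf g_j&=\frac{\mu_j(I+\mu_S\cdot\mathbf I)}{E_*}+B_j\cdot\mathbf I+O(|\mathbf I|^2/j).
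\end{aligned}
\end{equation}
The symmetric matrix $A$ and the vectors $B_j=O(1/j)$ do not depend on $I$ or $K$.
\end{lemma}

\begin{proof}
Since $Z$ commutes with $E$, its monomials are functions of $I$ times $\mathfrak m=w_{j_1}\cdots w_{j_m}$. For $Z_0:=(I+\Lambda)^2/2E_*$ we have
\begin{equation}\label{hom}
\{Z_0,\mathfrak m\}=\ii\,\frac{I+\Lambda}{E_*}(\nu_{j_1}+\dots+\nu_{j_m})\,\mathfrak m .
\end{equation}
If $m\le K$ and $\mathfrak m$ has degree at most two in $\zeta_\perp$, the divisor is $k\cdot\nu_S+\nu_i+\nu_j$, with $|k|\le K$ and $i,j\in\cN_0$. These divisors are bounded away from zero unless $k=0$ and $i+j=0$. For $k\ne0$ this is the hypothesis. For $k=0$ it follows from $\nu_j\in(j-1,j)$, $j\in\cJ$, and $\mu_j\to0$. The exceptional monomials depend only on the actions.

For $m=3,\dots,K$ in turn, we remove the other monomials of degree $m$ in $\zeta$ and at most two in $\zeta_\perp$. The generator is obtained by multiplying their coefficients by $\ii E_*/(I\sum\nu_{j_l})$. The term containing $\Lambda$ in \eqref{hom} has higher degree, as do all the other new terms.

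It remains to check that the generator is regular. Fix the tangential factors, for which there are finitely many choices, and the harmonic $e^{\ii k_0\theta}$. The corresponding part of the Hamiltonian and its gradient are $O(e^{-s|k_0|})$ for some $s>0$, by Cauchy's estimates. Its linear part in $\zeta_\perp$ has at most one coefficient. Its quadratic part is supported on one line $i+j=\text{const}$, so the norm of its gradient from $\ell^2_{3/2}$ to $\ell^2_{5/2}$ is a weighted supremum of the coefficients. Bounded multipliers preserve these bounds, and the sum over $k_0$ converges in a smaller strip.

The independence of $A$ and $B_j$ from $I$ and $K$ follows from formula \eqref{quartic} below.
\end{proof}

\subsection{Estimate of the twist}

Set $W_{ij}:=d^2Z(\eta_*)[h_i,h_j]$ and $T_{ijk}:=d^3Z(\eta_*)[h_i,h_j,h_k]$. By \eqref{Z} and Proposition \ref{spec}(c),
\begin{equation}\label{WT}
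|W_{ij}|\lesssim\frac{e^{-\sigma|i+j|}}{\sqrt{|ij|}},\qquad|T_{ijk}|\lesssim\frac{e^{-\sigma|i+j+k|}}{\sqrt{|ijk|}} .
\end{equation}
The symmetry $-\tau_\pi$ of $Z$ fixes $\eta_*$ and multiplies $h_j$ by $(-1)^{j+1}$. Hence $T_{ijk}=0$ unless $i+j+k$ is odd.

Write the cubic part of \eqref{ZPsi} as $Z_3^\flat+Z_3^\perp$, where $Z_3^\perp$ collects the terms with no tangential factor. The generator $\chi$ which removes $Z_3^\flat$ changes the quartic part by the terms of degree four in $\{\frac12Z_3^\flat+Z_3^\perp,\chi\}$. Only the bracket in $\zeta$ contributes to them. So the new quartic part is
\begin{equation}\label{quartic}
Z(h)-\frac{W(h)^2}{2E_*}+\frac18\sum\mathtt e\,\sgn(k)\frac{T_{j_1j_2k}\,T_{j_3j_4,-k}}{\nu_k-\nu_{j_3}-\nu_{j_4}}\,w_{j_1}w_{j_2}w_{j_3}w_{j_4}.
\end{equation}
The sum runs over the terms whose second factor $T$ has an index in $\pm S$. The weight $\mathtt e$ is $1$ if the first factor also has such an index, and $2$ otherwise.

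Let $C_{ij}$ be the second derivative, with respect to $|\zeta_i|^2$ and $|\zeta_j|^2$, of the part of \eqref{quartic} which depends only on the actions. Then $A_{ab}=C_{J_aJ_b}$ and $(B_j)_a=C_{J_aj}$.

Fix once and for all a closed ball $\cB\subset(1,2)^n$ on which the coordinates $x_a$ are pairwise distinct and the matrix $\big((2-\delta_{ab})/\max(x_a,x_b)\big)$ is invertible. Such a ball exists near $(1,\dots,1)$, since at that point every eigenvalue is $2n-1$ or $-1$.

\begin{lemma}[Twist]\label{twist}
Let $J\in N\cB$ be $4$-nonresonant, with $N$ large. The following estimates hold, with constants depending only on $\cB$. For the sphere,
\[
A_{ab}=\frac{2-\delta_{ab}}{\max(J_a,J_b)}+O(N^{-2}),\qquad B_j=O(N^{-1}).
\]
For the string there are real numbers $\beta<0$ and $\beta_j=\beta/j+O(j^{-2})$, independent of $J$, such that
\[
A_{ab}=\frac{\beta-\frac32\delta_{ab}}{J_aJ_b}+O(N^{-3}),\qquad(B_j)_a=\frac{\beta_j}{J_a}+O(N^{-2}).
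\]
In both cases $A$ is invertible.
\end{lemma}

\begin{proof}
Let $i\in S$, $j\in\cJ$ and $j'=\pm j$. If $T_{ij'k}\ne0$, then $|\nu_i+\nu_{j'}+\nu_k|\gtrsim1$. Indeed, either $|i+j'+k|\ge5$, or $|i+j'+k|\in\{1,3\}$ and two of the indices have modulus $\gtrsim N$. In the latter case the divisor is at least $1-\sup|\mu_l|-O(1/N)$.

In the sum in \eqref{quartic} we keep the terms with $j_1+j_2=0$, and we do the same for the two factors of $W(h)^2$. By \eqref{WT}, the other contributions of these two expressions to $C_{ij}$ are bounded by a constant times
\[
\sum_{j'=\pm j,\ j'\ne-i}\Big(|W_{ij'}|^2+\sum_k|T_{ij'k}|^2\Big)\lesssim e_{ij}:=\sum_{j'=\pm j,\ j'\ne-i}\frac1{ij|i+j'|}.
\]
Note that $e_{ij}=O(N^{-2})$ always, and $e_{ij}=O(N^{-3})$ if $j\in S$. In the terms we keep, the weights of the two positions of the pair $\{i,-i\}$ add up to $2$. Therefore
\begin{equation}\label{Cij}
C_{ij}=\big(1-\tfrac12\delta_{ij}\big)d^4Z[h_i,h_{-i},h_j,h_{-j}]-\frac{W_{i,-i}W_{j,-j}}{E_*}+\sum_{k\in\cJ_\pm}\frac{T_{i,-i,k}T_{j,-j,-k}}{|\nu_k|}+O(e_{ij}).
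\end{equation}

\emph{Sphere.} The first term is $(2-\delta_{ij})/\max(i,j)$ and the second is $-4/(ij)$. The third vanishes, since $T_{ijk}\neq0$ requires $|i+j+k|=1$. This gives the estimates.

\emph{String.} Here
\[
\tfrac1{12}d^4Z[g_1,g_2,g_3,g_4]=\av{g_1g_2g_3g_4}+\av{g_1g_2}\av{g_3g_4}+\av{g_1g_3}\av{g_2g_4}+\av{g_1g_4}\av{g_2g_3}.
\]
Since $|h_i|^2=1/(2i)+O(i^{-2})$ uniformly on $\T$, the first term of \eqref{Cij} is
\[
\frac{12}i\|h_j\|^2-\frac{3\delta_{ij}}{2i^2}+O\Big(\frac1{i^2j}+e_{ij}\Big).
\]
Similarly, for all $i\in\cJ$ and uniformly in $k$,
\begin{equation}\label{diag}
W_{i,-i}=\frac ci+O(i^{-2}),\qquad T_{i,-i,k}=\frac{12}i\av{\eta_*h_k}+O(i^{-2}).
\end{equation}
By \eqref{WT}, $\sum_k|T_{j,-j,k}|\lesssim1/j$. Hence $C_{ij}=\beta_j/i-3\delta_{ij}/(2i^2)+O(i^{-2}j^{-1}+e_{ij})$, where
\[
\beta_j:=12\|h_j\|^2-\frac c{E_*}W_{j,-j}+12\sum_k\frac{\av{\eta_*h_k}T_{j,-j,-k}}{|\nu_k|}.
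\]
Applying \eqref{diag} to $j$, we find $\beta_j=\beta/j+O(j^{-2})$ with
\[
\beta=6-\frac{c^2}{E_*}+144\sum_k\frac{|\av{\eta_*h_k}|^2}{|\nu_k|}=6-\frac{c^2}{E_*}+72\sup_{h\in Y\setminus\{0\}}\frac{|\av{\eta_*h}|^2}{Q(h)} .
\]
The last identity follows from Proposition \ref{spec}(a). By \eqref{cbound} and Lemma \ref{coercive}, $\beta<6-\frac{20}3+\frac23=0$. In particular the matrix $(\frac32\delta_{ab}-\beta)$ is positive definite, so $A$ is invertible for large $N$.
\end{proof}

\section{Choice of the tangential sites}\label{sec.sites}

\begin{proposition}[Admissible sites]\label{sites}
For every $K\ge4$ there are infinitely many vectors $J$ of odd integers which are $K$-nonresonant, for which $A$ is invertible, and for which the system
\begin{equation}\label{bad}
k\cdot\nu_S+\nu_i+\nu_j=0,\qquad Ak+B_i+B_j=0
\end{equation}
has no solution with $k\in\Z^n\setminus\{0\}$ and $i,j\in\cN_0$.
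\end{proposition}

We shall take $J=mq$, with $q$ fixed and $m$ large. Two lemmas prepare the proof. For $k\ne0$ define
\[
P_k(x):=\sum k_ax_a,\qquad R_k(x):=\sum k_a/x_a,\qquad\Delta_k:=P_k^2-4P_k/R_k .
\]

\begin{lemma}[Choice of the direction]\label{direction}
Given $K$, there is a vector $q$ of odd integers in the cone over $\cB$ such that, for all $0<|k|\le K$:
\begin{enumerate}
\item[(i)] $P_k(q)R_k(q)\ne0$, and $P_k(q)R_k(q)\ne1$ unless $|k|=1$;
\item[(ii)] $\Delta_k(q)$ is not the square of an integer unless $|k|=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k$ has one nonzero entry $k_a$, then $P_kR_k=k_a^2$ and $\Delta_k=(k_a^2-4)q_a^2$, so any $q$ will do. Let $k$ have $s\ge2$ nonzero entries. Then $P_kR_k$ is not constant.

We claim that $\Delta_k$ is not the square of a linear form if $|k|\neq2$. Let $X$ be the product of the variables in the support of $k$. The polynomial $XR_k$ has degree $s-1$ and is coprime to $X$. If $\Delta_k$ is a polynomial, then $XR_k$ divides $P_k$. This forces $s=2$ and $k_b=\pm k_a$, so that $\Delta_k=k_a^2(x_a^2+x_b^2)\pm(2k_a^2-4)x_ax_b$. This is a square only if $k_a^2=1$, which proves the claim.

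Choose an open ball in $\cB$ on which (i) holds and none of the $\Delta_k$ with $s\ge2$, $|k|\ne2$ vanishes. Only the positive ones matter. For them $F_k:=\sqrt{\Delta_k}$ is analytic, homogeneous of degree one, and not linear. Choose $e\in2\Z^n$ such that no $\partial_eF_k$ is constant. Then choose $x$ in the ball such that all the $\partial_eF_k(x)$ are irrational.

Let $q^{(l)}=lx+O(1)$ have odd entries. For distinct integers $t,t'$, as $l\to\infty$,
\[
F_k(q^{(l)}+te)-F_k(q^{(l)}+t'e)\to(t-t')\partial_eF_k(x)\notin\Z .
\]
So for large $l$ and each $k$, at most one $t\in\{0,\dots,(2K+1)^n\}$ makes $F_k(q^{(l)}+te)$ an integer. Some $q=q^{(l)}+te$ therefore satisfies all the conditions.
\end{proof}

From now on we order the indices so that $|i|\le|j|$. The first equation in \eqref{bad} is equivalent to
\begin{equation}\label{p}
p:=k\cdot J+i+j=k\cdot\mu_S+\mu_i+\mu_j .
\end{equation}

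\begin{lemma}[Resonances of high order]\label{high}
There is $K_0=K_0(\cB)$ such that the following holds for $J$ as in Lemma \ref{twist} and $N$ large. For the sphere, \eqref{bad} has no solution with $|k|>K_0$. For the string, any such solution satisfies
\[
0<|i|\lesssim1,\qquad|p|\lesssim1,\qquad|k_a|\asymp N\ \text{ for all }a,
\]
and all the $k_a$ have the same sign.
\end{lemma}

\begin{proof}
All constants here depend only on $\cB$. For the sphere, $|Ak|\gtrsim|k|/N$ and $|B_i+B_j|\lesssim1/N$, which is enough.

For the string put $x_a:=k_a/J_a$. The second equation in \eqref{bad} gives
\[
\tfrac32x_a-\beta\sum\nolimits_bx_b=\beta_i+\beta_j+O\big((1+|x|)/N\big).
\]
As $\beta<0$, it follows that
\[
k_a=\kappa J_a+O(1),\qquad\kappa:=\frac{\beta_i+\beta_j}{\frac32-n\beta}=O(1).
\]
If $K_0$ is large, then $|\kappa|\gtrsim K_0/N$, and every $k_a$ has the sign of $\kappa$ and size $|\kappa|N$. The first equation in \eqref{bad} then gives $|j|\gtrsim|\kappa|N^2\gtrsim N$. So $\beta_j,\mu_j=O(1/N)$, whence $|\beta_i|\gtrsim K_0/N$ and $0<|i|\lesssim N/K_0$. By \eqref{p},
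\[
p=nc\kappa+\mu_i+O(N^{-1})=\frac1i\Big(\frac{3c}{3-2n\beta}+O\big(|i|^{-1}+K_0^{-1}\big)\Big).
\]
If $K_0$ and $|i|$ are both large, then $0<|p|<1$, which is impossible. So $i$ and $p$ are bounded. Since $\mu_i\notin\Z$, the first expression for $p$ shows that $|\kappa|\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sites}]
We may assume $K\ge K_0$. Take $q$ from Lemma \ref{direction} and put $\mathfrak q:=q_1\cdots q_n$. Constants may now depend on $q$ and $K$. Let $\mathcal Y$ be the countable set consisting of the real numbers among the $\sqrt{\Delta_k(q)}$, $0<|k|\le K$, and of the numbers $\mathfrak q(p-\mu_i)/c$, with $p\in\Z$ and $i\in\cJ_\pm$.

By Dirichlet's theorem on simultaneous approximation, there is a sequence of odd integers $m\to\infty$ such that $\dist((m-1)y,\Z)\to0$ for each $y\in\mathcal Y$. Thus
\begin{equation}\label{recur}
y\in\mathcal Y\ \text{ and }\ \dist(my,\Z)\to0\ \text{along a subsequence}\quad\Longrightarrow\quad y\in\Z .
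\end{equation}
We show that $J=mq$ has the required properties for all large $m$ in this sequence.

{\sc Step 1.} \emph{$J$ is $K$-nonresonant.}
Fix $0<|k|\le K$, and let $P,R,\Delta$ be the values of $P_k,R_k,\Delta_k$ at $q$. For large $m$, the number $k\cdot\mu_S=cR/m+O(m^{-3})$ is not an integer. As $i,j$ vary, the divisors $k\cdot\nu_S+\nu_i+\nu_j$ accumulate only on $k\cdot\nu_S+\Z$. It is therefore enough to show that none of them vanishes.

Suppose that \eqref{p} has a solution for infinitely many $m$. Its right hand side is bounded and $P\ne0$, so $|j|\gtrsim m$. Then $|p|\le\sup|\mu_l|+O(1/m)<1$, so $p=0$ and $\mu_i=O(1/m)$. Hence $i=0$ or $|i|\gtrsim m$.

If $i=0$, then $j=-mP$, and \eqref{mu} gives $R-1/P=O(m^{-2})$. So $PR=1$ and $|k|=1$. But then $|j|\in S$, a contradiction.

If $|i|\gtrsim m$, then $i+j=-mP$ and $1/i+1/j=-R/m+O(m^{-3})$. Thus $ij=m^2P/R+O(1)$ and
\[
(i-j)^2=m^2\Delta+O(1).
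\]
In particular $\Delta\ge0$. There are two cases.
\begin{itemize}
\item If $\Delta>0$, then $|i-j|=m\sqrt\Delta+O(1/m)$. By \eqref{recur}, $\sqrt\Delta$ is an integer, and so $|i-j|=m\sqrt\Delta$. By Lemma \ref{direction}, $|k|=2$. As $\Delta\neq0$, the vector $k$ has two entries $k_a,k_b\in\{\pm1\}$, and $\Delta=(k_aq_a-k_bq_b)^2$. Hence $\{i,j\}=\{-k_aJ_a,-k_bJ_b\}$, which contradicts $i,j\in\cN_0$.
\item If $\Delta=0$, then again $|k|=2$. Since the $q_a$ are distinct, $k$ has a single nonzero entry, and by symmetry we may take $k_a=-2$. Then $i=J_a-l$ and $j=J_a+l$, with $l\ne0$ bounded. By \eqref{mu},
\[
p=\mu_i+\mu_j-2\mu_{J_a}=2cl^2J_a^{-3}+O(m^{-4})\ne0,
\]
a contradiction.
\end{itemize}

{\sc Step 2.} \emph{System \eqref{bad} has no solution.}
By Step 1 and Lemma \ref{twist}, $A$ is invertible and any solution has $|k|>K_0$. For the sphere, Lemma \ref{high} concludes the proof.

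For the string, suppose that solutions exist for infinitely many $m$. By Lemma \ref{high} we may assume that $i$ and $p$ are fixed, and that $0<k_a\asymp m$ for all $a$. Then $j=p-i-k\cdot J$ is negative and $|j|\asymp m^2$. By \eqref{p} and \eqref{mu},
\[
\frac cm\sum_a\frac{k_a}{q_a}-(p-\mu_i)=d\sum_a\frac{k_a}{J_a^3}+\frac c{|j|}+O(m^{-3}).
\]
Since $d\ge0$ and $c>0$, the right hand side is positive and of exact order $m^{-2}$. Multiply by $m\mathfrak q/c$ and put $y:=\mathfrak q(p-\mu_i)/c$. We obtain $0<\dist(my,\Z)\lesssim1/m$. The upper bound and \eqref{recur} give $y\in\Z$, which contradicts the lower bound.
\end{proof}

\section{Existence of the invariant tori}\label{sec.kam}

\subsection{An abstract KAM theorem}

Let $\Pi\subset\R^{n+1}$ be a compact set of positive measure. Consider
\begin{equation}\label{NP}
\omega(\xi)\cdot y+\sum_{j\in\cN}\Omega_j(\xi)|\zeta_j|^2+P(\varphi,y,\zeta_\perp;\xi),\qquad\xi\in\Pi,
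\end{equation}
on the complex domain $\mathcal D(s,r):=\{|\im\varphi|<s,\ |y|<r^2,\ \|\zeta_\perp\|_{3/2}<r\}$. The vector field $X_P$ is measured by
\[
\sup_{\mathcal D(s,r)}\big(|\partial_yP|+r^{-2}|\partial_\varphi P|+r^{-1}\|\partial_{\zeta_\perp}P\|_{5/2}\big).
\]
Given $\alpha\in(0,1]$ and $M>0$, for a function $g$ of $\xi$ we write $|g|^*:=\sup|g|+\frac\alpha M\operatorname{Lip}g$. Fix $\tau:=2n+9$.

The following is Theorem A of \cite{P1}, with the accompanying statement on linear stability. In the notation of that paper it is the case $d=1$, $\delta=-1$, $a=0$, $p=3/2$, $\bar p=5/2$. Relabelling $\cN$, and rescaling time when $\cN$ consists of odd integers, affects only the constants.

\begin{theorem}[P\"oschel]\label{KAM}
Assume that:
\begin{enumerate}
\item[(A)] The map $\omega$ is $M$-Lipschitz and has an $L$-Lipschitz inverse. For $i,j\in\cN_0$ with $i+j\ne0$, one has $|\Omega_i+\Omega_j|\ge\frac12|i+j|$, and for each $\ell\in\Z^{n+1}$ the zero set of $\ell\cdot\omega+\Omega_i+\Omega_j$ has measure zero.
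\item[(B)] The functions $j(\Omega_j-j)$ are bounded by $1$ and are $M$-Lipschitz.
\item[(C)] $P$ is regular on $\mathcal D(s,r)$ and Lipschitz in $\xi$.
\end{enumerate}
There are $\gamma,C>0$, depending only on $n$, $s$, $\cN$ and an upper bound for $LM$, such that the following holds if $\mathcal E:=|X_P|^*\le\gamma\alpha$.

For $\xi$ in a Cantor set $\Pi_\alpha\subset\Pi$, the Hamiltonian \eqref{NP} has a real analytic, linearly stable invariant torus, on which the flow is linear with frequency $\omega^\infty(\xi)$. Its embedding is $C\mathcal E/\alpha$-close to $\varphi\mapsto(\varphi,0,0)$ in the norm $|\varphi|+r^{-2}|y|+r^{-1}\|\zeta_\perp\|_{5/2}$, and $|\omega^\infty-\omega|^*\le C\mathcal E$.

Moreover there are Lipschitz maps $\omega^{(m)},\Omega^{(m)}$ on $\Pi$, $m\ge0$, with $|\omega^{(m)}-\omega|^*+|j(\Omega^{(m)}_j-\Omega_j)|^*\le C\mathcal E$, such that $\Pi\setminus\Pi_\alpha$ is covered by the sets
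\[
\mathcal R^m_{\ell ij}:=\Big\{\xi\in\Pi:\ |\ell\cdot\omega^{(m)}+\Omega_i^{(m)}+\Omega_j^{(m)}|<C\alpha\frac{1+|i+j|}{(1+|\ell|)^\tau}\Big\},
\]
where $\ell\in\Z^{n+1}$, $i,j\in\cN_0$, $(\ell,i+j)\ne0$ and $2^m\le1+2|\ell|$.
\end{theorem}

\subsection{Smallness condition and measure estimate}

Fix $K:=12n+18$ and sites $J$ as in Proposition \ref{sites}. From now on constants may depend on $J$ and $f$, but not on $\ep$. Set
\[
\rho:=\ep^{1/K},\qquad r:=\rho^{2n+3}=\ep^{1/6},\qquad\alpha:=\ep\rho^{2n+2},\qquad\Pi:=[E_*,2E_*]\times[\rho,2\rho]^n .
\]
In $H_\ep\circ\Psi\circ\Gamma$ substitute $\theta=\varphi_0$, $I=\xi_0+y_0$ and $\zeta_{J_a}=\sqrt{\xi_a+y_a}\,e^{\ii\varphi_a}$. By \eqref{Heps}, \eqref{EPsi} and Lemma \ref{BNF} we obtain, up to a constant, a Hamiltonian \eqref{NP} with
\[
\omega(\xi)=(1,J)+\varsigma\ep\nabla\mathsf h(\xi),\qquad\Omega_j(\xi)=j+\varsigma\ep\,\mathsf g_j(\xi).
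\]
By \eqref{hg}, the Hessian of $\mathsf h$ on $\Pi$ is $\mathsf H+O(\rho)$, where the constant matrix $\mathsf H$ is invertible because $A$ is. We can thus take $M\asymp\ep$ and $L\asymp\ep^{-1}$. For small $\ep$, condition (B) and the bound $|\Omega_i+\Omega_j|\ge\frac12|i+j|$ hold.

\begin{lemma}[Size of the perturbation]\label{small}
For some $s>0$ independent of $\ep$, condition (C) holds and $\mathcal E\lesssim\ep r=\rho\alpha$.
\end{lemma}

\begin{proof}
We work on $\mathcal D(2s,2r)$, with $\xi$ in the complex $\rho/2$-neighbourhood of $\Pi$. Since $r^2\ll\rho$, the substitution is analytic there and $\|\zeta\|_{3/2}\lesssim\sqrt\rho$. Up to signs, $P/\ep$ is the sum of $R_1$, $R_2$, the transform of $\sqrt\ep R_\ep$, and Taylor remainders of order $|y|^2+|y|\|\zeta_\perp\|_{3/2}^2$. All of these are regular, and $\rho^{K/2}=\sqrt\ep=r^3$. Hence
\[
|P|\lesssim\ep r^3,\qquad\|\partial_{\zeta_\perp}P\|_{5/2}\lesssim\ep r^2 .
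\]
By Cauchy's estimates, $X_P$ has norm $O(\ep r)$ on $\mathcal D(s,r)$ and Lipschitz constant $O(\ep r/\rho)$. Finally $\alpha/M\lesssim\rho$.
\end{proof}

For $\ell=(k_0,k)\in\Z\times\Z^n$ and $i,j\in\cN_0$, put $p_{\ell ij}:=k_0+k\cdot J+i+j$ and
\[
v_{\ell ij}:=\frac{k_0+k\cdot\mu_S+\mu_i+\mu_j}{E_*}\,(1,\mu_S)+(0,Ak+B_i+B_j).
\]
By \eqref{hg}, for $\ell\ne0$ we have on $\Pi$
\begin{equation}\label{divisor}
\ell\cdot\omega+\Omega_i+\Omega_j=p_{\ell ij}+O(\ep|\ell|),\qquad\nabla_\xi(\ell\cdot\omega+\Omega_i+\Omega_j)=\varsigma\ep\,v_{\ell ij}+O(\ep\rho|\ell|).
\end{equation}

\begin{lemma}[Transversality]\label{transv}
There is $K_1$ such that $|v_{\ell ij}|\gtrsim|\ell|$ whenever $|\ell|\ge K_1$, and whenever $\ell\ne0$ and $p_{\ell ij}=0$.
\end{lemma}

\begin{proof}
The difference $v_{\ell ij}-\mathsf H\ell$ is bounded, and tends to zero as $\min(|i|,|j|)\to\infty$. This settles the case $|\ell|\ge K_1$. If $0<|\ell|<K_1$ and $p_{\ell ij}=0$, then $i+j$ is bounded, so it also settles all but finitely many of these triples.

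For the remaining ones we need only $v_{\ell ij}\ne0$. When $p_{\ell ij}=0$, the equation $v_{\ell ij}=0$ is the system \eqref{bad}. By Proposition \ref{sites} it forces $k=0$. Then $\nu_i+\nu_j=0$, so $i+j=0$ and $k_0=0$, contrary to $\ell\ne0$.
\end{proof}

By \eqref{divisor} and Lemma \ref{transv}, for small $\ep$ each divisor with $\ell\ne0$ either has modulus at least $1/2$ on $\Pi$, or is strictly monotone in the direction $v_{\ell ij}$. This completes the verification of (A). By Lemma \ref{small}, Theorem \ref{KAM} applies.

\begin{lemma}[Measure estimate]\label{measure}
One has $|\Pi\setminus\Pi_\alpha|\lesssim\rho|\Pi|$.
\end{lemma}

\begin{proof}
The corrections $\omega^{(m)}-\omega$ and $j(\Omega_j^{(m)}-\Omega_j)$ have size $O(\ep r)$ and Lipschitz constant $O(M\mathcal E/\alpha)=O(\ep\rho)$. So \eqref{divisor} also holds for the corrected frequencies, with the gradient bound understood in the Lipschitz sense.

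Suppose that $\mathcal R^m_{\ell ij}\ne\emptyset$. Then $\ell\ne0$ and $|i+j|\lesssim|\ell|$. Moreover $|\ell|\ge K_1$ or $p_{\ell ij}=0$. By Lemma \ref{transv}, the divisor is monotone with slope $\gtrsim\ep$ on lines parallel to $v_{\ell ij}$. By Fubini's theorem,
\[
|\mathcal R^m_{\ell ij}|\lesssim t_\ell^2,\qquad t_\ell:=\rho^{n+1}|\ell|^{(1-\tau)/2}=\rho^{n+1}|\ell|^{-n-4}.
\]
Fix $m$ and $\ell$. There are $O(|\ell|/t_\ell)$ relevant pairs with $\min(|i|,|j|)\le1/t_\ell$, and together they contribute $O(|\ell|t_\ell)$.

For the other pairs, $\Omega^{(m)}_i+\Omega^{(m)}_j=i+j+O(\ep t_\ell)$. Their resonant sets lie in the $O(|\ell|)$ sets
\[
\{\xi\in\Pi:\ |\ell\cdot\omega^{(m)}+p|\lesssim\ep t_\ell\},\qquad p\in\Z,\quad|p|\lesssim|\ell| .
\]
Each of these has measure $O(t_\ell)$, by monotonicity in the direction $\mathsf H\ell$. Summing over $m$ and $\ell$,
\[
|\Pi\setminus\Pi_\alpha|\lesssim\rho^{n+1}\sum_{\ell\in\Z^{n+1}\setminus\{0\}}|\ell|^{-n-3}\log(2+|\ell|)\lesssim\rho^{n+1}.
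\]
Since $|\Pi|=E_*\rho^n$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
For small $\ep$ the set $\Pi_\alpha$ has positive measure. The map $\omega^\infty$ differs from $\xi\mapsto\varsigma\ep\mathsf H\xi$ by a map with Lipschitz constant $O(\ep\rho)$, so it is bi-Lipschitz. Hence $\omega^\infty(\Pi_\alpha)$ has positive measure, and it lies within $O(\ep)$ of $(1,J)$. Let $\mathcal O_\ep$ be this set with the null set of rationally dependent vectors removed.

All our changes of variables are analytic diffeomorphisms, and they are symplectic up to the constant factor of the rescaling. They therefore map the tori of Theorem \ref{KAM} to elliptic tori of \eqref{string}, respectively \eqref{sphere}. This proves (i).

On such a torus $\theta=\varphi_0+O(\rho)$, $I=\xi_0+O(\rho)$ and $\|\zeta\|_{3/2}\lesssim\sqrt\rho$. In the original variables, with $\lambda:=\xi_0/E_*\in[1,2]$, this gives
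\[
\eta=\sqrt{\lambda\ep/\kappa_0}\;\tau_{\varphi_0}\eta_*+O(\sqrt{\ep\rho})\quad\text{in }H^2(\T).
\]
As $\rho=\ep^\delta$, this is \eqref{shape}, after a shift of $\varphi_0$ in the case of the sphere.
\end{proof}

\end{document}
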